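# Complete ionization of hydrogen by a periodic electric field of any strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hydrogen atom in a monochromatic electric field of any nonzero amplitude, any frequency and any polarization has no Floquet bound states, and that it ionizes completely from every initial state. The same holds for every nonzero trigonometric polynomial field of mean zero, for one-electron molecules with fixed nuclei, and for every compactly supported $L^2$ potential in three dimensions.

## 1. Introduction

Consider the Schrödinger equation in a spatially uniform electric field,
$$i\partial_t\Psi=\big(-\Delta+V(x)+E(t)\cdot x\big)\Psi,\qquad \Psi(t)\in L^2(\mathbb R^3).\tag{1.1}$$
We assume throughout:

**(E)** $E:\mathbb R\to\mathbb R^3$ is a nonzero trigonometric polynomial with period $T$ and mean zero.

**(V)** $V\in L^2_{\rm loc}(\mathbb R^3)$ is real, is harmonic outside some ball, and tends to zero at infinity.

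Then $V(x)=-Z/|x|+O(|x|^{-2})$ for some real $Z$. Examples are hydrogen, the molecular potentials $-\sum_j Z_j/|x-x_j|$, and their compactly supported $L^2$ perturbations. Let $U(t,s)$ be the unitary propagator of (1.1), defined in §2.

**Theorem 1.** *Assume (E) and (V). Suppose that $Z>0$ or that $V$ has compact support.*

*(a) The monodromy operator $U(T,0)$ has no eigenvalues.*

*(b) For every initial state in $L^2(\mathbb R^3)$ and every $r<\infty$,*
$$\lim_{t\to\pm\infty}\int_{|x|\le r}|\Psi(x,t)|^2dx=0,\qquad \lim_{t\to\pm\infty}\big\|\mathbf 1_{(-\infty,0]}(-\Delta+V)\Psi(t)\big\|=0 .$$

Thus the electron leaves every bounded region, and the total population of the bound states tends to zero. There is no smallness, genericity, symmetry or non-resonance assumption.

For the remaining potentials in (V), the proof excludes all eigenvalues except possibly the single threshold value. We obtain no ionization rate, and we do not treat several electrons.

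### Previous results

Costin, Costin, Lebowitz and Rokhlenko [4] proved complete ionization at arbitrary amplitude for a one-dimensional delta well whose strength is modulated generically. They also found periodic modulations for which ionization fails. In their Remark 6 they left open the "physically important case of an external electric dipole field". The strongest relevant results that I know are these.

* **Weak fields.** Yajima [18] and Graffi and Yajima [9] developed the resonance theory of (1.1). Møller and Skibsted [13] proved a limiting absorption principle, exponential decay of non-threshold eigenfunctions, and second-order perturbation theory, allowing Coulomb singularities. These methods show that a given bound state dissolves in a weak field if a golden-rule coefficient does not vanish.
* **Dipole fields of any strength.** Costin, Lebowitz and Stucchio [5] proved complete ionization under (E) for the one-dimensional delta potential.
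* **The Coulomb potential at any forcing strength.** Costin, Lebowitz and Tanveer [6] proved complete ionization when $E(t)\cdot x$ is replaced by $\Omega(|x|)\sin(\omega t-\theta)$, with $\Omega$ positive on a ball and zero outside it. Other localized forcings are treated in [2, 3].

Fields of nonzero mean behave like static fields and are covered by different methods [12]. For mean zero, scattering theory describes the orthogonal complement of the point spectral subspace; see [17] and its references. To my knowledge, Theorem 1 was open for hydrogen in the field $E_0\cos\omega t$, and for general compactly supported potentials.

### Method

We pass to the frame in which the nucleus moves along a periodic orbit $a(t)$, and prove two estimates for a hypothetical bound state at complex times.

The first is crude. At a distant point that moves with the nucleus, the wave function is holomorphic for $\operatorname{Im}t>0$ and has finite order in $e^{-it}$ (§5).

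The second is the main new ingredient. When one space coordinate is made imaginary, the bound state has spectrum in a forward light cone, on which $-\Delta$ is *negative*. Evolution towards positive imaginary time, normally a backward heat equation, is therefore stable (§6). At such times $a(t)$ is exponentially large, and it carries the moving point into a region where the wave function is very small. Together the two estimates force superexponential decay in space, and hence vanishing (§7).

The use of complex time and the Phragmén–Lindelöf principle comes from [5], where the solutions on the two half-lines are explicit. We also use ideas of Froese and Herbst [8] in §3, Agmon and Nirenberg [1] in §4, Sjöstrand and Zworski [16] in §5, and Osterwalder and Schrader [14] in §6. The passage from (a) to (b) follows Enss's method [7].

## 2. Setting

By scaling we may take $T=2\pi$. Let $a$ be the periodic solution of $\ddot a=2E$ with mean zero:
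$$a(t)=\sum_{|j|\le N}a_je^{-ijt},\qquad N\ge1,\quad a_N\ne0 .$$
Define $\psi$ and $u$ by
$$\Psi=\exp\Big(-\tfrac i2\dot a\cdot x-\tfrac i4\int_0^t|\dot a|^2\Big)\psi,\qquad \psi(x,t)=u(x+a(t),t).$$
Then (1.1) is equivalent to each of
$$i\partial_t\psi=(-\Delta+i\dot a\cdot\nabla+V)\psi,\tag{2.1}$$
$$i\partial_tu=(-\Delta+W)u,\qquad W(y,t)=V(y-a(t)).\tag{2.2}$$
The operators in (2.1) are self-adjoint on $H^2$ and generate a unitary propagator preserving $H^2$ [15, Theorem X.70]. This defines $U(t,s)$.

An eigenvector of $U(2\pi,0)$ gives a *Floquet solution*: $\psi(t+2\pi)=e^{-2\pi i\lambda}\psi(t)$ with $\lambda\in\mathbb R$. The threshold case is $\lambda\in\mathbb Z$. In §§2–8 we fix a Floquet solution and write
$$\psi=\sum_n\psi_n(x)e^{-i\lambda_nt},\qquad u=\sum_nu_n(y)e^{-i\lambda_nt},\qquad\lambda_n=\lambda+n .$$

Put $H_0=-\Delta+V$. Tested against $H^2$, equation (2.1) gives
$$(H_0-\lambda_n)\psi_n=-\sum_jj\,a_j\cdot\nabla\psi_{n-j}.$$
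The resolvent $(H_0+i)^{-1}$ maps $H^{-1}$ to $H^1$ and $L^2$ to $H^2$. Using these two facts in turn,
$$\|\psi_n\|_{H^2}\le C\langle n\rangle,\qquad\langle n\rangle=1+|n|.\tag{2.3}$$

Cutting $V$ off inside a large ball and applying $\Delta$, we find $R_0$ and a finite real measure $\nu$ supported in $|z|<R_0$ such that
$$V(x)=\int\frac{d\nu(z)}{|x-z|}\qquad(|x|\ge R_0).\tag{2.4}$$
Put $R=R_0+\max_{\mathbb R}|a|+1$. In orthonormal coordinates we write $y=(y_1,y')$. The dot product on $\mathbb C^3$ is bilinear. Constants $c,C>0$ may depend on the solution and may change from line to line.

## 3. Exponential decay

**Lemma 2.** *If $Z>0$ or $\lambda\notin\mathbb Z$, then for some $\kappa\in(0,1)$,*
$$e^{2\kappa|y|}u\in L^2(\mathbb R^3\times(0,2\pi)).\tag{D}$$

*Proof.* For $r=|y|>R$ we have
$$(-\Delta-Z/r-\lambda_n)u_n=f_n,\qquad f=-(W+Z/r)u,\qquad|f|\le Cr^{-2}|u|.\tag{3.1}$$
In particular $u_n\in H^2(r>R+1)$. For $0<\epsilon<1$ define $h$ by
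$$h(0)=0,\qquad h'(r)=3\kappa(1+\epsilon r)^{-3/4}(1+\epsilon^3r)^{-1}.$$
This function is bounded and increases to $3\kappa r$ as $\epsilon\downarrow0$. We claim that for small $\kappa$ and large $r_0$,
$$\langle n\rangle^{1/2}\|r^{-1/2}e^h\varphi\|\le C\|re^h(-\Delta-Z/r-\lambda_n)\varphi\|,\qquad\varphi\in C_c^\infty(r>r_0),\tag{3.2}$$
uniformly in $n$ and $\epsilon$.

Work in $L^2(dr;L^2(S^2))$, with $w=re^h\varphi$ and $g=re^h(-\Delta-Z/r-\lambda_n)\varphi$. Then
$$g=-w''+2h'w'+\big(h''-h'^2-r^{-2}\Delta_{S^2}-Z/r-\lambda_n\big)w .$$
If $\lambda_n<0$, then
$$\operatorname{Re}\langle g,w\rangle\ge(|\lambda_n|-9\kappa^2-|Z|/r_0)\|w\|^2\ge c\langle n\rangle\|w\|^2,$$
which implies (3.2). If $\lambda_n\ge0$, integration by parts gives
$$2\operatorname{Re}\langle g,rw'-\tfrac14w\rangle=\langle(\tfrac12+4rh')w',w'\rangle+\tfrac12\|r^{-1}\nabla_{S^2}w\|^2+\langle Qw,w\rangle,$$
$$Q=\tfrac32\lambda_n+\frac Z{2r}+\tfrac32h'^2+2rh'h''-h''-rh''' .$$
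Here $|h''|+r|h'''|\le C\kappa/r$, and
$$\tfrac32h'^2+2rh'h''\ge-2h'^2\frac{\epsilon^3r}{1+\epsilon^3r}\ge-9\kappa^2(\epsilon r)^{-3/2}(\epsilon^3r)^{1/2}=-\frac{9\kappa^2}r .$$
By hypothesis, $\lambda_n=0$ occurs only if $Z>0$. Hence $Q\ge c\langle n\rangle/r$ for $r>r_0$, and Cauchy–Schwarz gives (3.2). By cutting off at infinity, (3.2) extends to all $\varphi\in H^2$ supported in $r>r_0$ for which its right side is finite.

Apply it to $\chi u_n$, where $\chi=0$ for $r\le r_1$ and $\chi=1$ for $r\ge r_1+1$. The local energy estimate for (3.1) gives
$$\|[\Delta,\chi]u_n\|\le C\langle n\rangle^{1/2}\big(\|u_n\|+\|f_n\|_{L^2(r>R)}\big).$$
Divide (3.2) by $\langle n\rangle^{1/2}$, square, and sum over $n$. In space-time norms this gives
$$\|r^{-1/2}e^h\chi u\|^2\le C\|r^{-1}e^h\chi u\|^2+C(r_1).$$
For large $r_1$ the first term on the right is absorbed. Now let $\epsilon\downarrow0$. ∎

## 4. Continuation in space

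Let $\mathfrak h=L^2(\mathbb R^2\times(0,2\pi))$. We regard $u$ and $\psi$ as $\mathfrak h$-valued functions of the first space coordinate. Put $R_1=2R+1$.

**Lemma 3.** *Assume (D). In any orthonormal coordinates, $u$ and $\psi$ extend holomorphically to $\zeta=\xi+i\eta$ with $\xi\ge R_1$, and*
$$\|u(\zeta)\|_{\mathfrak h}+\|\psi(\zeta)\|_{\mathfrak h}\le C\exp\big(-\kappa\xi+C|\eta|^{2/3}\big).\tag{4.1}$$
*The constants do not depend on the coordinates.*

*Proof.* Let $B=-\Delta_{y'}-i\partial_t$, which is self-adjoint on $\mathfrak h$ with the Floquet boundary condition. For $\xi>R$, equation (2.2) reads $u''=(B+W(\xi))u$. Hence $u(R)$ and $u'(R)$ exist in $\mathfrak h_{-1}$, the dual of the domain of $B$, with norms controlled by $\|u\|_{L^2}$.

Let $J_0$ be the Bessel function. By (2.4) and the formula $(\xi^2+\rho^2)^{-1/2}=\int_0^\infty e^{-\sigma\xi}J_0(\sigma\rho)\,d\sigma$,
$$W(\xi)=\int_0^\infty e^{-\sigma(\xi-R)}w(\sigma)\,d\sigma,$$
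where the multiplication operators $w(\sigma)$ satisfy $\|w(\sigma)\|\le\|\nu\|e^{-\sigma}$.

By (D), the function $\hat u(s)=\int_R^\infty e^{s(\xi-R)}u(\xi)\,d\xi$ is holomorphic for $\operatorname{Re}s<2\kappa$ and bounded on each smaller half-plane. It satisfies
$$(s^2-B)\hat u(s)=u'(R)-su(R)+\int_0^\infty w(\sigma)\hat u(s-\sigma)\,d\sigma.\tag{4.2}$$
For $s=\rho+id$ with $\rho\ge\kappa$ and $d\neq0$, self-adjointness gives
$$\|(s^2-B)^{-1}\|_{\mathfrak h\to\mathfrak h}\le\frac1{2\rho|d|},\qquad\|(s^2-B)^{-1}\|_{\mathfrak h_{-1}\to\mathfrak h}\le\frac{C\langle s\rangle^2}{|d|}.$$
So (4.2) is a Volterra equation on each horizontal half-line $\rho\ge\kappa$, $d\ne0$. Its unique continuous solution extends $\hat u$.

The extension is holomorphic. Indeed, its complex difference quotients converge uniformly for $\rho\le3\kappa/2$. For larger $\rho$ they solve Volterra equations whose coefficients and data converge uniformly on bounded intervals.

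From (4.2),
$$\|\hat u(\rho+id)\|\le\frac{C\langle s\rangle^3}{|d|}+\frac C{|d|}\int_\kappa^\rho\|\hat u(\rho'+id)\|\frac{d\rho'}{\rho'} .$$
Gronwall's inequality gives
$$\|\hat u(s)\|\le C\langle s\rangle^3|d|^{-1}(\rho/\kappa)^{C/|d|}.$$
For $|d|\ge1$ this is a polynomial bound. For $0<|d|\le1$, using $\log(\rho/\kappa)\le C\sqrt\rho$, it gives
$$\|\hat u(\rho+id)\|\le C\exp(\rho/2+Cd^{-2}).\tag{4.3}$$

Write the Laplace inversion formula on $\operatorname{Re}s=\kappa$ and test it against $C_c^\infty(R+\frac12,\infty)$. The bounds allow us to move the contour to the boundary $\gamma_d$ of the half-strip $\{\operatorname{Re}s\ge\kappa,\ |\operatorname{Im}s|\le d\}$, for any $0<d\le1$. Thus
$$u(\zeta)=\frac1{2\pi i}\int_{\gamma_d}e^{-s(\zeta-R)}\hat u(s)\,ds .$$
By (4.3) this is holomorphic for $\xi>R+\frac12$. For $\xi\ge R+1$ its norm is at most $C\exp(-\kappa\xi+d|\eta|+Cd^{-2})$. Take $d=\langle\eta\rangle^{-1/3}$.

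Finally, the series $\sum_k\frac{1}{k!}\,(a(t)_1)^k\,\partial_\zeta^ku(\zeta,x'+a(t)',t)$ continues $\psi$. Cauchy's estimates on discs of radius $R$ give the bound for it. ∎

**Lemma 4.** *Condition (D) implies:*

**(A)** *There are $R_2,\epsilon_0>0$ such that every $\psi_n$ extends holomorphically to*
$$\Omega=\{x+ix^*:\ |x|>R_2,\ |x^*|<\epsilon_0|x|\},$$
*with $|\psi_n|\le C|x|^{-2}$ there, uniformly in $n$.*

*Proof.* Let $r=|x_0|$ be large. Choose orthonormal coordinates in which all three components of $x_0$ equal $r/\sqrt3$, and put $f(x)=\psi_n(x_0+rx)$. Apply (4.1) in each coordinate, with Cauchy's estimates on discs of radius $r/8$:
$$\|\partial_j^kf\|_{L^2(|x|<1/4)}\le C^{k+1}k!\,e^{-cr},\qquad j=1,2,3 .$$
Take cutoffs $\chi_k\in C_c^\infty(|x|<1/4)$, equal to $1$ for $|x|<1/8$, with $|\partial^\alpha\chi_k|\le(Ck)^{|\alpha|}$ for $|\alpha|\le k$ [10, §1.4]. Leibniz's rule and Plancherel's theorem give $\|\chi_kf\|_{H^k}\le C^{k+1}k^ke^{-cr}$. By Sobolev's inequality, $f$ extends to a complex ball of fixed radius, with bound $Ce^{-cr}$. ∎

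We enlarge $R_2$ and reduce $\epsilon_0$ so that $V$, given by (2.4), is bounded and holomorphic in $\Omega$.

## 5. Finite order in complex time

**Proposition 5.** *Assume (A). There are $R_3,\varrho>0$ such that, for real $|x|>R_3$ and $\operatorname{Im}t>0$, the series $\psi(x,t)=\sum\psi_n(x)e^{-i\lambda_nt}$ converges, is real analytic in $x$, and is holomorphic in $t$. Moreover*
$$\log|\psi(x,t)|\le Ce^{\varrho\operatorname{Im}t}\qquad(|x|>R_3,\ \operatorname{Im}t\ge1).\tag{5.1}$$

We use a deformation of $\mathbb R^3$. Let $\chi_1(r)$ be smooth and nondecreasing, with $\chi_1=0$ for $r\le2R_2$ and $\chi_1=1$ for $r\ge3R_2$. For a sufficiently small fixed $\epsilon>0$, put
$$X(x)=(1+i\epsilon\chi_1(|x|))x,\qquad M=DX,\qquad\nabla_X=M^{-1}\nabla,\qquad\Delta_X=\nabla_X\cdot\nabla_X .$$
The matrix $\operatorname{Im}M$ is symmetric and nonnegative, and equals $\epsilon I$ for $|x|\ge3R_2$. Let $d(x,z)$ be the principal square root of $(X(x)-X(z))\cdot(X(x)-X(z))$. Then $|d|$ is comparable to $|x-z|$, we have $\operatorname{Im}d\ge0$, and
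$$\operatorname{Im}d\ge c|x-z|\quad\text{if }\max(|x|,|z|)\ge6R_2.\tag{5.2}$$
Indeed, in that case at least a third of the segment $[x,z]$ lies outside the ball of radius $3R_2$. For $k\ge1$ define
$$G_kf(x)=\int\frac{e^{ikd(x,z)}}{4\pi d(x,z)}f(z)\det M(z)\,dz .$$

**Lemma 6.** *For $f\in H^2$ we have $G_k(-\Delta_X-k^2)f=f$. If a vector field $\alpha$ is bounded in $C^1$ and vanishes for $|x|\le6R_2$, then*
$$\|G_k\|_{L^{4/3}\to L^4}+\|G_k\|_{L^4\to L^4}+\|G_k\,\alpha\cdot\nabla\|_{L^4\to L^4}\le Ck^{-1/16}.$$

*Proof.* The operator $\Delta_X$ is formally symmetric for the bilinear pairing with density $\det M$. Off the diagonal, $e^{ikd}/d$ is the restriction of a holomorphic solution of the Helmholtz equation. At $z=x$, the leading singularity of the kernel is $\det M/\big(4\pi\sqrt{M(x-z)\cdot M(x-z)}\big)$, with $M=M(x)$. This is a fundamental solution of $-\Delta_X$ with $M$ frozen: for real $M$ near $I$ by a change of variables, and for complex $M$ by analyticity. Green's formula gives the identity on $C_c^\infty$, and density gives it on $H^2$.

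Take $\chi_0\in C_c^\infty$ equal to $1$ for $|x|\le6R_2$. By (5.2), the kernel of $G_k-\chi_0G_k\chi_0$ is bounded by $Ce^{-ck|x-z|}/|x-z|$. After integration by parts, the kernel of $G_k\,\alpha\cdot\nabla$ is bounded by
$$C\big(k|x-z|^{-1}+|x-z|^{-2}\big)e^{-ck|x-z|}.$$
Young's inequality bounds the required norms of these operators by $Ck^{-1/2}$.

The operator $\chi_0G_k\chi_0$ is uniformly bounded from $L^{6/5}$ to $L^6$, by the Hardy–Littlewood–Sobolev inequality. By interpolation and the compact support of $\chi_0$, it remains to show that its norm on $L^2$ is $O(k^{-1/4})$.

Decompose the kernel dyadically into pieces with $|x-z|\sim\rho\le C$. Localize $x$ and $z$ further to balls of radius $\rho/100$ with bounded overlap. After rescaling, each piece is $\rho^2$ times an operator $\mathcal T$ with kernel $e^{i\mu\Phi}A$, where $\mu=k\rho$. Here $A$ is smooth and uniformly bounded with its derivatives, $\operatorname{Im}\Phi\ge0$, and $\Phi=|x-z|+O(\epsilon)$ in $C^3$.

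Choose the first axis perpendicular to the line joining the centres of the two balls. Then $|\partial_{x_1}\partial_{z_1}\operatorname{Re}\Phi|\ge c$. Freeze the other variables. One integration by parts in $z_1$ bounds the kernel of the one-dimensional operator $\mathcal T\mathcal T^*$ by $C\min(1,\mu^{-1}|x_1-\tilde x_1|^{-2})$. Schur's test gives $\|\mathcal T\|\le C\mu^{-1/4}$. Summing $\rho^2(k\rho)^{-1/4}$ over dyadic $\rho\le C$ finishes the proof. ∎

*Proof of Proposition 5.* By (2.3) and (A), $\|\psi_n\circ X\|_{H^2}\le C\langle n\rangle$. So $\psi^X=\sum(\psi_n\circ X)e^{-i\lambda_nt}$ is an $H^2$-valued distribution in $t$. It solves (2.1) with $\nabla$ replaced by $\nabla_X$ and $V$ replaced by $V\circ X\in L^2+L^\infty$.

We remove the first-order term in the region where (5.2) gives no damping. Set
$$\phi=e^{-i\Theta}\psi^X,\qquad\Theta=\tfrac12\chi_0(x)\,\dot a(t)\cdot X(x).$$
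The new first-order term is $i(\dot a-2\nabla_X\Theta)\cdot\nabla_X$, which vanishes for $|x|\le6R_2$. All coefficients of the new equation are trigonometric polynomials in $t$ of degree at most $2N$. Thus $\|\phi_n\|_{H^2}\le C\langle n\rangle$, and
$$(-\Delta_X-\lambda_n)\phi_n=-(V\circ X)\phi_n+\sum_{|j|\le2N}(\alpha_j\cdot\nabla+\beta_j)\phi_{n-j},\tag{5.3}$$
with $\alpha_j$ as in Lemma 6 and $\beta_j$ bounded. Apply that lemma with $k=\sqrt{\lambda_n}$. For large positive $n$,
$$\|\phi_n\|_4\le Cn^{-1/32}\max_{|j|\le2N}\|\phi_{n+j}\|_4 .$$
Iterate this $\lfloor n/4N\rfloor$ times. All indices stay in $[n/2,3n/2]$, so $\|\phi_n\|_4\le Ce^{-cn\log n}$ for $n\ge2$.

Since $|e^{i\Theta}|\le\exp(Ce^{N|\operatorname{Im}t|})$, the $j$th Fourier coefficient of $e^{i\Theta}$ is $O(e^{-c|j|\log\langle j\rangle})$, uniformly in $x$. Hence $\|\psi_n\circ X\|_4\le Ce^{-cn\log n}$ as well. By (A), these functions are uniformly Lipschitz for large $|x|$. With a smaller $c$, it follows that
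$$|\psi_n((1+i\epsilon)x)|\le Ce^{-cn\log n}\qquad(x\text{ real and large},\ n\ge2).$$

For real $v$ with $|v|\le3\epsilon|x|$, the function $\zeta\mapsto\psi_n((1+i\epsilon)(x+\zeta v))$ is holomorphic and bounded by $C$ for $|\zeta|<2$. It obeys the last estimate on the real diameter. The two-constants theorem gives the same estimate at $\zeta=i$, with a smaller $c$.

The points so obtained fill a complex neighbourhood of $\{x\in\mathbb R^3:|x|>R_3\}$, for some $R_3$. There $|\psi_n|\le Ce^{-cn\log n}$ for $n\ge2$, and $|\psi_n|\le C$ for all $n$. Summing the series proves the proposition. ∎

## 6. The spectrum condition and the forward estimate

Assume (D) throughout this section, and fix orthonormal coordinates with first basis vector $e$. For $p=(\sigma,q)\in\mathbb R\times\mathbb R^2$ and $y\in\mathbb C^3$, put
$$\mathbf e_p(y)=e^{-\sigma y_1+iq\cdot y'},\qquad\delta_e(y)=\operatorname{Re}y_1-|\operatorname{Im}y'|,$$
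$$\mathcal K=\{\sigma\ge\sqrt{\kappa^2+|q|^2}\},\qquad\mathcal K_0=\{\sigma\ge|q|\}.$$
The function $\delta_e$ depends only on $e$. It is Lipschitz, superadditive and positively homogeneous. Also $\mathcal K+\mathcal K_0\subset\mathcal K$, and $|\mathbf e_p(y)|\le e^{-\sigma\delta_e(y)}$ for $p\in\mathcal K_0$.

By (4.1), $v=e^{-\zeta^{3/4}}u$ belongs to the $\mathfrak h$-valued Hardy space of the half-plane $\operatorname{Re}\zeta>R_1$. The Paley–Wiener theorem gives
$$v(y,t)=\int\mathbf e_p(y)\,\tilde v(p,t)\,dp,\qquad e^{-R_1\sigma}\tilde v\in L^2(\mathbb R^3\times(0,2\pi)).\tag{6.1}$$

**Lemma 7.** *The function $\tilde v$ is supported in $\mathcal K$.*

*Proof.* Let $\mathcal G$ be the space of compactly supported Gevrey functions of order $5/4$ on $\mathbb R^3$. It is dense in $C_c^\infty$ and admits partitions of unity [10, §1.4]. For $h\in\mathcal G$ put $\varphi_h(y)=\int h(p)\mathbf e_p(-y)\,dp$. If $\sigma\le\sigma_h$ on $\operatorname{supp}h$, repeated integration by parts gives
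$$|\varphi_h(\xi+i\eta,y')|\le C\exp\big(\sigma_h\xi-c(|\eta|+|y'|)^{4/5}\big)\qquad(\xi\ge0,\ y'\in\mathbb R^2).$$

Fix $n$. Let $O_\beta$ be the rotation by $\beta$ in the $(y_1,y_2)$-plane. Let $f_\beta(\zeta,y')$ be the continuation of $u_n\circ O_\beta$ given by Lemma 3, and define
$$\ell_\beta(h)=\iint(f_\beta\varphi_h)(\xi+i\eta,y')\,d\eta\,dy' .$$
This converges by (4.1), and is independent of $\xi>R_1$ by Cauchy's theorem. Letting $\xi\to\infty$ shows that
$$\ell_\beta(h)=0\ \text{ for all }\beta,\quad\text{if }\operatorname{supp}h\subset\{\sigma<\kappa\}.\tag{6.2}$$

For real $\zeta$ we have $\partial_\beta f_\beta=(\zeta\partial_{y_2}-y_2\partial_\zeta)f_\beta$. By Vitali's theorem, $f_\beta(\zeta)$ is weakly continuous in $\beta$ also for complex $\zeta$. The identity, integrated in $\beta$ and tested in $y'$, therefore extends to complex $\zeta$. Integration by parts gives
$$\partial_\beta\ell_\beta(h)=-i\,\ell_\beta(Kh),\qquad K=q_2\partial_\sigma+\sigma\partial_{q_2},$$
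where $q=(q_2,q_3)$. The flow of $K$ consists of Lorentz boosts. Let $h_\alpha$ be $h$ composed with this flow at time $\alpha$. Then $(\partial_\beta+i\partial_\alpha)\ell_\beta(h_\alpha)=0$, so $\ell_\beta(h_\alpha)$ is an entire function of $\beta+i\alpha$.

Let $p_0\notin\mathcal K$. After rotating $y'$, assume that its $q_3$ component is zero. Some boost maps a neighbourhood of $p_0$ into $\{\sigma<\kappa\}$. For $h$ supported in this neighbourhood, (6.2) shows that the entire function vanishes on a line, and so vanishes identically. By a partition of unity, $\ell_0(h)=0$ whenever $\operatorname{supp}h\cap\mathcal K=\emptyset$.

It remains to pass from $u$ to $v$. Let $\theta_\epsilon(\zeta)=\int_0^1k(\sigma)e^{-\epsilon\sigma\zeta}d\sigma$, where $k\ge0$ is Gevrey of order $5/4$, is supported in $[0,1]$, and has integral $1$. Then $\theta_\epsilon u$ is in the Hardy space. Its transform is supported in $\mathcal K$, because $\theta_\epsilon\varphi_h=\varphi_{\tilde h}$ with $\tilde h\in\mathcal G$ supported in $\operatorname{supp}h-[0,\epsilon]\times\{0\}$.

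Multiplication by $e^{-\zeta^{3/4}}$ acts on transforms as convolution with a probability measure on $\{\sigma\ge0,\ q=0\}$. So the transform of $\theta_\epsilon v$ is also supported in $\mathcal K$. Finally, $\theta_\epsilon v\to v$ in the Hardy space as $\epsilon\downarrow0$. ∎

**Proposition 8.** *There is a constant $C$ with the following property. Let $x\in\mathbb R^3$, let $t=t_0+i\tau$ with $t_0$ real and $\tau>0$, and put $y=x+a(t)$. Suppose that $D\ge C(1+\tau)$ and*
$$\delta_e\big(y-a(t_0+is)\big)\ge D\qquad(0\le s\le\tau).\tag{6.3}$$
*Then the function of Proposition 5 satisfies*
$$|\psi(x,t)|\le C\exp\Big(|y|^{3/4}+C\tau-\tfrac\kappa2\sqrt{D\operatorname{Re}y_1}\Big).\tag{6.4}$$

*Proof.* **Step 1: the transformed equation.** Let $\mathsf m$ be the measure $dq/(2\pi|q|)$ on the cone $\sigma=|q|$. The Weyl formula says that $|y|^{-1}=\int\mathbf e_p(y)\,d\mathsf m(p)$ for real $y$ with $y_1>0$. By (2.4),
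$$W(y,t)=\int\mathbf e_p(y)\,d\mu_t(p),\qquad d\mu_t(p)=\Big(\int\mathbf e_p(-z-a(t))\,d\nu(z)\Big)d\mathsf m(p).$$
On bounded sets of $p$, the measure $\mu_t$ is an entire function of $t$.

Put $g=\zeta^{3/4}$. The functions $2g'$ and $-(g'^2+g'')$ are combinations of negative powers of $\zeta$. They are therefore transforms of measures $\gamma_1,\gamma_2$ on $\{\sigma\ge0,\ q=0\}$ with $\int e^{-\sigma}d|\gamma_j|<\infty$. Equation (2.2), continued in $\zeta$, becomes
$$i\partial_t\tilde v=-(\sigma^2-|q|^2)\tilde v+\gamma_1*(\sigma\tilde v)+\gamma_2*\tilde v+\mu_t*\tilde v.\tag{6.5}$$

All three measures are supported in $\mathcal K_0$. Hence $\tilde v_S=\mathbf 1_{\sigma\le S}\tilde v$ satisfies a closed linear differential equation in $L^2(\mathcal K\cap\{\sigma\le S\})$, whose coefficient is a bounded operator entire in $t$. Each $\tilde v_S$ thus extends to an entire function of $t$. By uniqueness these extensions are compatible, and they define $\tilde v(\cdot,t)\in L^2_{\rm loc}(\mathcal K)$ for all complex $t$.

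**Step 2: an energy estimate.** For $w\in\mathbb C^3$ let $\|f\|_w=\|\mathbf e_p(w)f(p)\|_{L^2(dp)}$. Convolution with a measure $\mu$ has norm at most $\int|\mathbf e_p(w)|\,d|\mu|$. Suppose that
$$\operatorname{Re}w_1\ge1,\qquad\delta_e(w-a(t))\ge R_0+1.\tag{6.6}$$
Then the three convolution terms in the equation for $\tilde v_S$ have total norm at most $C_0(1+S)$.

For real time increments, the first term of (6.5) generates a unitary group. For upward increments we have $\partial_\tau=i\partial_t$, and this term is dissipative because $\sigma^2-|q|^2\ge0$ on $\mathcal K$. So if (6.6) holds on a horizontal or upward vertical segment from $t'$ to $t''$, then
$$\|\tilde v_S(t'')\|_w\le e^{C_0(1+S)|t''-t'|}\|\tilde v_S(t')\|_w.\tag{6.7}$$

First apply (6.7) on the real axis with $w=R_1e$. With (6.1) and the Floquet condition, this gives $\sup_{t\in\mathbb R}\|\tilde v_S(t)\|_{L^2}\le Ce^{CS}$. Hence $\sup_{t\in\mathbb R}\|\tilde v(t)\|_{R_4e}<\infty$ for some $R_4$.

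For $p\in\mathcal K$ and $Y_1\ge|Y'|$, Cauchy–Schwarz gives $\sigma Y_1+q\cdot Y'\ge\kappa\sqrt{Y_1^2-|Y'|^2}$. Therefore, for real $t_0$ and $\delta_e(w)\ge R_4$,
$$\|\tilde v(t_0)\|_w\le C\exp\Big(-\kappa\sqrt{(\delta_e(w)-R_4)(\operatorname{Re}w_1-R_4)}\Big).\tag{6.8}$$

Now let $x,t,y$ be as in the statement, and take $w=y-(C_0\tau+1)e$. If the constant in $D\ge C(1+\tau)$ is large, then (6.3) implies (6.6) on the segment $[t_0,t]$. It also implies $\delta_e(w)-R_4\ge D/2$ and $\operatorname{Re}w_1-R_4\ge\frac12\operatorname{Re}y_1$. Split $\mathcal K$ into the layers $S-1<\sigma\le S$. By Cauchy–Schwarz, (6.7) and (6.8),
$$\begin{aligned}\int|\mathbf e_p(y)\tilde v(p,t)|\,dp&\le C\sum_{S=1}^\infty S\,e^{-(C_0\tau+1)(S-1)}e^{C_0(1+S)\tau}\|\tilde v(t_0)\|_w\\&\le C\exp\Big(2C_0\tau-\tfrac\kappa2\sqrt{D\operatorname{Re}y_1}\Big).\end{aligned}\tag{6.9}$$

**Step 3: identification.** It remains to show that
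$$\psi(x,t)=e^{y_1^{3/4}}\int\mathbf e_p(y)\,\tilde v(p,t)\,dp,\qquad y=x+a(t).\tag{6.10}$$
Suppose first that $x_1$ is very large in terms of $\tau$. Then the estimate (6.9) applies at all times in the strip $0\le\operatorname{Im}t'\le\tau+1$, with locally uniform convergence. So the right side of (6.10) is continuous in $(x,t')$ and holomorphic inside the strip. For real times it equals the original Floquet solution. Its Fourier coefficients are therefore $\psi_n(x)$, and (6.10) follows.

In general, (6.3) at $s=\tau$ gives $x_1\ge D>R_3$. Replace $x$ by $x+\xi e$. Both sides of (6.10) are continuous for $\xi\ge0$ and real analytic for $\xi>0$. They agree for large $\xi$, and hence at $\xi=0$. ∎

## 7. Exponentially decaying Floquet solutions vanish

For real $t_0$ put $b=a_Ne^{-iNt_0}$. Then
$$a(t_0+is)=e^{Ns}b+O(e^{(N-1)s})\qquad(s\ge0).\tag{7.1}$$

**Lemma 9.** *There is a unit vector $\vartheta\in\mathbb R^3$ such that, for all but finitely many $t_0$ modulo $2\pi$, some unit vector $e$ satisfies*
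$$e\cdot\vartheta>0,\qquad e\cdot\operatorname{Re}b>0,\qquad\delta_e(b)\ge0.\tag{7.2}$$

*Proof.* Suppose $a_N\cdot a_N\ne0$. Take $\vartheta$ orthogonal to $\operatorname{Re}a_N$ and $\operatorname{Im}a_N$. Except for finitely many $t_0$, we have $2\operatorname{Re}b\cdot\operatorname{Im}b=\operatorname{Im}(b\cdot b)\ne0$. Then one of the vectors $e_0=\pm\operatorname{Im}b/|\operatorname{Im}b|$ has $\delta_{e_0}(b)=e_0\cdot\operatorname{Re}b>0$. Tilt it slightly towards $\vartheta$.

Suppose $a_N\cdot a_N=0$, which is the case of circular polarization. Then $\operatorname{Re}b$ and $\operatorname{Im}b$ are orthogonal, have equal length, and rotate in a fixed plane as $t_0$ varies. For a unit vector $e$ in this plane, $\delta_e(b)=e\cdot\operatorname{Re}b-|e\cdot\operatorname{Re}b|$. Take $\vartheta$ in the plane. Exclude the $t_0$ for which $\operatorname{Re}b$ points opposite to $\vartheta$, and let $e$ bisect the angle between $\vartheta$ and $\operatorname{Re}b$. ∎

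In this section and the next, let $\epsilon=1/(9N)$. For large $L$ put
$$I_L=\{\tau:\ L^{1+\epsilon}\le e^{N\tau}\le L^{1+3\epsilon}\},$$
and let $\tau_L$ be the midpoint of $I_L$.

Fix $t_0$ and $e$ satisfying (7.2). Let $x=L\vartheta+O(1)$ be real, let $\tau\in I_L$, and put $y=x+a(t_0+i\tau)$. Since $(1+3\epsilon)(1-1/N)<1$, formula (7.1) gives
$$y-a(t_0+is)=L\vartheta+(e^{N\tau}-e^{Ns})b+o(L)\qquad(0\le s\le\tau).$$
Consequently, for large $L$,
$$\delta_e\big(y-a(t_0+is)\big)\ge cL,\qquad e\cdot\operatorname{Re}y\ge cL^{1+\epsilon},\qquad|y|^{3/4}\le CL.\tag{7.3}$$

**Lemma 10.** *Assume (A). There is a finite set $\mathcal S$ of values $t_0$ allowed in Lemma 9 with the following property. Let $|x|>R_3$ and let $L$ be large. If*
$$|\psi(x,t_0+i\tau)|\le m\le1\qquad(t_0\in\mathcal S,\ \tau\in I_L),$$
*then $|\psi(x,t)|\le Cm^{1-C/L}$ on the whole line $\operatorname{Im}t=\tau_L$.*

*Proof.* Choose $\mathcal S$ so that the gaps of $\mathcal S+2\pi\mathbb Z$ are at most $w_0=\epsilon/(N(2\varrho+1))$. The vertical segments above these points divide the strip $\operatorname{Im}t\in I_L$ into rectangles. Each has width at most $w_0$ and half-height $H=(\epsilon/N)\log L$.

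Seen from the middle line, the horizontal sides of such a rectangle have harmonic measure at most $3e^{-H/w_0}=3L^{-2\varrho-1}$. On those sides, $\log|\psi|\le CL^{2\varrho}$ by (5.1). On the vertical sides $|\psi|\le m$, since $|\psi|$ is $2\pi$-periodic. The two-constants theorem gives the result. ∎

**Proposition 11.** *A Floquet solution satisfying (D) is zero.*

*Proof.* Let $x=L\vartheta+x'$, with $x'$ in a bounded subset of $\vartheta^\perp$. Proposition 8 and (7.3) give
$$|\psi(x,t_0+i\tau)|\le\exp(-cL^{1+\epsilon/2})\qquad(t_0\in\mathcal S,\ \tau\in I_L)$$
for large $L$. Apply Lemma 10, and compute Fourier coefficients on the line $\operatorname{Im}t=\tau_L=O(\log L)$. For each $n$ we get
$$|\psi_n(L\vartheta+x')|\le C_n\exp(-cL^{1+\epsilon/2}).\tag{7.4}$$

Let $\varphi\in C_c^\infty(\vartheta^\perp)$. By Lemma 3, the function
$$\zeta\mapsto e^{-\zeta^{3/4}}\int\psi_n(\zeta\vartheta+x')\varphi(x')\,dx'$$
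is bounded and holomorphic for $\operatorname{Re}\zeta>R_1$. By (7.4) it decays faster than every exponential on the real axis, so it vanishes by the Phragmén–Lindelöf principle. Thus $\psi_n=0$ in a half-space. By (A), $\psi_n=0$ for $|x|>R_2$, for every $n$.

It remains to continue into the ball. The functions $\phi_n$ of (5.3) are now supported in $|x|\le R_2$, where $X(x)=x$ and $\alpha_j=0$. Hence
$$|(\Delta+\lambda_n)\phi_n|\le Q\sum_{|j|\le2N}|\phi_{n-j}|,\qquad Q=\mathbf 1_{|x|\le R_2}(|V|+C)\in L^{3/2}.$$
We use the uniform Sobolev inequality of Kenig, Ruiz and Sogge [11]: for compactly supported $f\in H^2(\mathbb R^3)$,
$$\|e^{sx_1}f\|_6\le C\|e^{sx_1}(\Delta+\mu)f\|_{6/5},$$
with $C$ independent of $s,\mu\in\mathbb R$.

Suppose that not all $\phi_n$ vanish, and let $\xi_0$ be the supremum of $x_1$ over their supports. For $s,\gamma>0$ put
$$\mathcal N(s)=\sup_n\langle n\rangle^{-1}\|e^{s(x_1-\xi_0+\gamma)}\phi_n\|_6<\infty .$$
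Hölder's inequality gives
$$\mathcal N(s)\le C\|Q\|_{L^{3/2}(\xi_0-\gamma<x_1<\xi_0)}\,\mathcal N(s)+C .$$
For small $\gamma$, this shows that $\mathcal N(s)$ stays bounded as $s\to\infty$. So every $\phi_n$ vanishes for $x_1>\xi_0-\gamma$, a contradiction. ∎

Lemma 2 and Proposition 11 prove Theorem 1(a) when $Z>0$. They also exclude $\lambda\notin\mathbb Z$ for every $V$ satisfying (V).

## 8. The threshold for compactly supported potentials

Let $V$ have compact support. In the remaining case we may take $\lambda=0$. It suffices to prove (D).

We have $(-\Delta-n)u_n=f_n$, where $f=-Wu$. The functions $f_n$ are supported in $|y|\le R$ and are bounded in $L^1$. For $n>0$, Rellich's theorem gives $u_n=0$ for $|y|>R$. For $n\le0$,
$$u_n=\frac{e^{-\sqrt{|n|}\,|y|}}{4\pi|y|}*f_n.\tag{8.1}$$
So (D) holds if $u_0$ vanishes outside a ball. Suppose it does not. Then
$$u_0(y)=P(y)|y|^{-2l-1}+O(|y|^{-l-2}),$$
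where $P\ne0$ is a homogeneous harmonic polynomial of degree $l$. Since $u_0\in L^2$, we have $l\ge1$. Formula (8.1) now implies (A), so Proposition 5 and Lemma 10 apply. It also gives
$$\psi_0(L\vartheta)=P(\vartheta)L^{-l-1}+O(L^{-l-2}).\tag{8.2}$$
The finitely many conditions (7.2) for $t_0\in\mathcal S$ are open in $\vartheta$. We may therefore assume that $P(\vartheta)\ne0$.

Fix $t_0\in\mathcal S$ and use coordinates with first vector $e$. By the Weyl formula, each $u_n$ with $n\le0$ extends to $\delta_e(y)>4R$ as
$$u_n(y)=\frac1{8\pi^2}\int\mathbf e_p(y)F_n(p)\frac{dq}\sigma,\qquad\sigma=\sqrt{|n|+|q|^2},\qquad F_n(p)=\int\mathbf e_p(-z)f_n(z)\,dz .$$
Since $|F_n|\le Ce^{R\sigma}$, we have $|u_n(y)|\le Ce^{-\sqrt{|n|}\,\delta_e(y)/2}$ for $n<0$.

For $n=0$, the homogeneous Taylor terms of $\mathbf e_p(-z)$ are harmonic polynomials in $z$. Those of degree less than $l$ integrate to zero against $f_0$. Thus $|F_0|\le C\sigma^le^{R\sigma}$, and
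$$|u_0(y)|\le C\delta_e(y)^{-l}\int|\mathbf e_p(y)|^{1/2}d\mathsf m\le C\delta_e(y)^{-l}\big(\delta_e(y)\operatorname{Re}y_1\big)^{-1/2}.$$

Take $x=L\vartheta$ and $t=t_0+i\tau$ with $\tau\in I_L$. The argument of Step 3 in Proposition 8 gives $\psi(x,t)=\sum_{n\le0}u_n(x+a(t))e^{-int}$. By (7.3),
$$|\psi(L\vartheta,t_0+i\tau)|\le CL^{-l-1-\epsilon/2}.$$
Lemma 10 gives the same bound on the line $\operatorname{Im}t=\tau_L$, and hence for the mean value $\psi_0(L\vartheta)$. This contradicts (8.2), and completes the proof of Theorem 1(a). ∎

## 9. Proof of Theorem 1(b)

By time reversal it suffices to consider $t\to+\infty$. Now let $u(t)$ be any solution of (2.2), and let $\tilde U$ be the propagator of that equation. Write $p=-i\nabla$, $\mathbf 1_r=\mathbf 1_{|y|\le r}$ and $\mathcal F=\tilde U(2\pi,0)$. By part (a), the spectral measure of $u(0)$ for $\mathcal F$ has no atoms.

**Step 1: compactness.** By local smoothing, the map $\varphi\mapsto\mathbf 1_re^{it\Delta}\varphi$ is compact from $L^2$ to $L^2(\mathbb R^3\times(0,2\pi))$. It follows that
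$$\varphi_j\rightharpoonup0\quad\Longrightarrow\quad\sup_{0\le s\le2\pi}\|(\tilde U(s,0)-e^{is\Delta})\varphi_j\|\to0.\tag{9.1}$$
For $V\in C_c^\infty$ this is a consequence of Duhamel's formula. A general $V$ is a limit of such potentials in $L^2+L^\infty$. By the Strichartz estimates, the propagators then converge in norm, uniformly on bounded time intervals [19].

In particular, $f(\mathcal F)-f(e^{2\pi i\Delta})$ is compact for every continuous $f$ on the circle. Suppose that $u(2\pi m_j)\rightharpoonup0$ along integers $m_j\to\infty$. Then $\|f(e^{2\pi i\Delta})u(2\pi m_j)\|\to\|f(\mathcal F)u(0)\|$. Take $f$ supported on short arcs and use (9.1). Since there are no atoms, for every $K<\infty$,
$$\lim_{\varepsilon\downarrow0}\ \limsup_{j\to\infty}\ \sup_{0\le s\le2\pi,\ |p_0|\le K}\|\mathbf 1_{|p-p_0|\le\varepsilon}\,u(2\pi m_j+s)\|=0.\tag{9.2}$$

Such a sequence $m_j$ exists by Wiener's theorem. By (9.1) and local smoothing, $\int_0^{2\pi}\|\mathbf 1_ru(2\pi m_j+s)\|^2ds\to0$ for every $r$. After passing to a subsequence, there is an $s$ such that
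$$\varphi_j:=u(t_j)\to0\ \text{ in }L^2_{\rm loc},\qquad t_j=2\pi m_j+s .$$

**Step 2: a propagation estimate.** Let $J(y)$ and $\eta(p)$ be real symbols of order zero. Suppose that, in suitable coordinates, $y_1\ge c|y|$ on $\operatorname{supp}J$ and $\pm p_1\ge c\langle p\rangle$ on $\operatorname{supp}\eta$. We claim that for every $r$,
$$\lim_{j\to\infty}\ \sup_{\pm(t-t_j)\ge0}\|\mathbf 1_r\tilde U(t,t_j)\,\eta(p)J\varphi_j\|=0.\tag{9.3}$$

We treat the plus sign; the other follows by time reversal. Choose a symbol $0\le\chi\le1$ of order zero that equals $1$ on $\operatorname{supp}\eta$ and is supported in $p_1\ge\gamma>0$. Choose $f$ with $f=0$ on $(-\infty,\frac12]$, $f=1$ on $[1,\infty)$, and $f'=g^2$ with $g$ smooth. For large $\rho_0$ put
$$\rho=\rho_0+\gamma(t-t_j),\qquad Q(t)=\chi(p)f(y_1/\rho)\chi(p).$$
Then $0\le Q\le1$. With $g=g(y_1/\rho)$,
$$\partial_tQ+i[-\Delta,Q]\ge\rho^{-1}\chi\,g(2p_1-\gamma)g\,\chi\ge-C\rho^{-2}.$$
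The last inequality holds because $g$ acts in $p_1$ by convolution with a Schwartz function of width $1/\rho$, while $\operatorname{supp}\chi$ is separated from $\{2p_1\le\gamma\}$.

The convolution kernel of $\chi(p)$ is $O(|z|^{-3})$ near $0$ and decays rapidly at infinity. The function $W_\rho=f(4y_1/\rho)W$ has Lipschitz constant $O(\rho^{-2})$, so $\|[W_\rho,Q]\|\le C\rho^{-2}$. The remainder $W-W_\rho$ is bounded in $L^2+L^\infty$, and its support has distance at least $\rho/4$ from that of $f(y_1/\rho)$. So $\|(W-W_\rho)Q\|\le C\rho^{-2}$. Likewise $\|\mathbf 1_rQ\|\le C/\rho$ when $\rho\ge4r$.

It follows that, along any solution of norm at most $C$, the expectation of $1-Q(t)$ increases by at most $C/\rho_0$ on $[t_j,\infty)$. In the state $\eta(p)J\varphi_j$, its initial value tends to zero as $j\to\infty$. This is because $[\eta(p),J]$ is compact and $(1-f(y_1/\rho_0))J$ has compact support. Hence the upper limit in (9.3) is at most $C\rho_0^{-1/2}$. Let $\rho_0\to\infty$.

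**Step 3: conclusion.** Fix $\varepsilon>0$. Take finite partitions of unity $\{J_\alpha\}$ on $|y|\ge1$ and $\{\eta_\beta\}$ on $|p|\ge\varepsilon$, with sums at most $1$ everywhere. Choose them to consist of nonnegative symbols that vanish near $0$ and are supported in cones of half-angle $\pi/8$. Each pair $(J_\alpha,\eta_\beta)$ satisfies the hypothesis of Step 2 with one of the two signs.

For a pair with the minus sign, apply (9.3) to $(J_\alpha^2,\eta_\beta^2)$ at $t=0$:
$$\|\eta_\beta J_\alpha\varphi_j\|^2=\langle u(0),\tilde U(0,t_j)\eta_\beta^2J_\alpha^2\varphi_j\rangle+o(1)\to0 .$$
For the pairs with the plus sign, apply (9.3) for $t\ge t_j$. Summing over all pairs,
$$\limsup_{t\to\infty}\|\mathbf 1_ru(t)\|\le\limsup_{j\to\infty}\|\mathbf 1_{|p|\le\varepsilon}\varphi_j\| .$$
By (9.2), the right side tends to zero with $\varepsilon$. Since $a$ is bounded on $\mathbb R$, this proves the first limit in (b).

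In particular $u(t)$ and $\Psi(t)$ tend weakly to zero, so (9.2) holds with $m_j=j$. Let $0\le f\le1$ be continuous, with $f=1$ on $(-\infty,0]$ and $f=0$ on $[\varepsilon^2,\infty)$. The operator $f(H_0)-f(-\Delta)$ is compact. Therefore
$$\limsup_{t\to\infty}\|\mathbf 1_{(-\infty,0]}(H_0)\Psi(t)\|\le\limsup_{t\to\infty}\|\mathbf 1_{|p-\dot a(t)/2|\le\varepsilon}\,u(t)\| .$$
Letting $\varepsilon\downarrow0$ and using (9.2) proves the second limit. ∎
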